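\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, a4wide, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Orb}{\mathcal O}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the hyperbolic volume of a long periodic orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K32; Secondary 37D20, 37D35, 37C27}
\keywords{Asymptotic invariant, hyperbolic volume, entropy, helicity, Anosov flow}

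\begin{abstract}
We prove that the complement of a typical orbit of period $T$ of a transitive three-dimensional Anosov flow has hyperbolic volume asymptotic to $vhT$, where $h$ is the entropy and $v$ is a universal constant. The volume is therefore an asymptotic knot invariant that helicity does not determine.
\end{abstract}

\maketitle

A periodic orbit of a flow in dimension three is a knot, and the growth of its invariants with the period should say something about the flow. This idea goes back to Arnold~\cite{Arnold}, who showed that the linking of long orbits of a volume-preserving flow is governed by the helicity. For ergodic flows, the signature~\cite{GG}, Vassiliev invariants~\cite{BM} and the slice genus~\cite{Baader} have since been treated, and so has the genus when the flow is right-handed~\cite{DR}. Each time, the limit is a function of the helicity. In his study of the Alexander polynomials of Lorenz knots, Dehornoy~\cite{Dehornoy} asks whether further knot invariants have such limits, and whether helicity always controls them. We answer both questions for the hyperbolic volume, in the case of Anosov flows.

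Let $\Phi$ be a smooth transitive Anosov flow on a closed orientable $3$-manifold~$M$. Let $F$ be a H\"older function on~$M$, let $\mu$ be its equilibrium state, and let $h$ be the entropy of~$\mu$. Fix a large enough constant~$L$. We denote by $K_T$ a random primitive periodic orbit with period in $[T-L,T]$, an orbit~$K$ being chosen with probability proportional to $\exp\int_KF$. This is the usual way of approximating $\mu$ by periodic orbits. For $F=0$ the choice is uniform and $h$ is the topological entropy. If $\Phi$ preserves a volume, then $\mu$ is this volume for a suitable~$F$. We write $v_3=1.0149\ldots$ for the volume of the regular ideal tetrahedron.

\begin{thm}\label{Main}
There is a constant $v$, with $0<v\le 2v_3$, such that for all $M$, $\Phi$ and~$F$ as above, the manifold $M\sm K_T$ is hyperbolic with probability tending to~$1$, and
\[
\frac{\Vol(M\sm K_T)}{T}\ \longrightarrow\ v\,h\qquad\text{in probability, as }T\to\infty.
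\]
\end{thm}

So the entropy can be read from the knot type and the period of a single typical orbit. The limit is not a function of the helicity (Corollary~\ref{C:Helicity}). Invariants of vector fields that are modelled on knot invariants and differ from helicity were already known~\cite{FH, DRtrunk}, but they are defined by minimizing over the whole vector field, rather than as limits along individual orbits.

Volumes of orbit complements have mostly been studied for geodesic flows on hyperbolic surfaces. Bergeron, Pinsky and Silberman~\cite{BPS} gave an upper bound that is linear in the length. Rodr\'iguez Migueles~\cite{RM} gave a combinatorial lower bound, and Cremaschi, Krifka, Mart\'inez-Granado and Vargas Pallete~\cite{CKMV} obtained a sublinear lower bound for generic geodesics. Hyperbolicity for more general Anosov flows is studied in~\cite{FPS}. The point of Theorem~\ref{Main}, beyond the order of growth, is that the limit exists and that its ratio to the entropy depends neither on the manifold, nor on the flow, nor on the measure.

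The idea of the proof is as follows. At scale $T^{-1/2}$, the orbit meets a transversal in a Poisson process. A small box containing $k$ of these points defines a random permutation, to which we attach a volume of order $k\log k$ by means of bounded cocycles. This defines~$v$. We must then show that the volume of $M\sm K_T$ is the sum of these local contributions. The lower bound is the delicate part, since the piece of the knot that runs through a box is a trivial braid, and its contribution could a priori be undone elsewhere. We project every ideal simplex to every box, at random, and show that no simplex is seen by appreciably more boxes than a small simplex is (Proposition~\ref{P:Key}). The local cocycles then add up to a global one, with almost no loss in the norm.

Our projections are modelled on the subsurface projections of Masur and Minsky~\cite{MM}, and Lemma~\ref{L:Central} on Behrstock's inequality~\cite{Behrstock}. The principle that a simplex should count in only one piece of a decomposition appears in~\cite{AgolHaken}. Since the $3$-sphere carries no Anosov flow, our theorem does not cover Lorenz knots themselves; see Section~\ref{S:Questions}.

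Section~\ref{S:Prelim} describes the triangulation of $M\sm K_T$ and its local statistics. Section~\ref{S:Comb} defines~$v$ and proves the estimate on projections. Section~\ref{S:Volume} contains the proof of Theorem~\ref{Main}, two corollaries and some questions.

\section{Preliminaries}\label{S:Prelim}

In this section we triangulate $M\sm K_T$ using empty rectangles, and show that these rectangles are locally those of a Poisson process.

\subsection{The orbit space and the veering triangulation}

The orbit space $\Orb$ of the flow lifted to the universal cover $\wt M$ is a plane with two transverse foliations~\cite{Barbot, Fenley}. We call the unstable leaves \emph{horizontal} and the stable ones \emph{vertical}. Leaves are properly embedded lines, and two of them meet at most once. A \emph{rectangle} is an embedded square on which the foliations are the coordinate ones. A leaf that meets two intersecting rectangles meets their intersection. Hence pairwise intersecting rectangles have a common point, as one sees by intersecting all of them with a fixed one.

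The lifts of a periodic orbit $K$ form a closed discrete set $P\subset\Orb$, with at most one point on each leaf. A rectangle is \emph{empty} if its interior misses~$P$. It is \emph{maximal} if moreover each side has a point of $P$ in its interior. Let $Y$ be the universal cover of $\Orb\sm P$. The group $\Gamma=\pi_1(M\sm K)$ acts on~$Y$ and on the lifts of the punctures, which we call \emph{cusps}. Each lift of a maximal rectangle gives four cusps. We order them as (left, right, bottom, top) and call this quadruple a \emph{tetrahedron}.

\begin{theorem}[Agol and Gu\'eritaud, see \cite{LMT, Tsang}; hyperbolicity by \cite{HRST}]\label{T:AG}
Suppose that $P$ meets every perfect-fit rectangle, that is, every properly embedded rectangle with one corner removed. Then the tetrahedra form finitely many $\Gamma$-orbits and give an ideal triangulation of $M\sm K$. This manifold is hyperbolic.
\end{theorem}

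With our ordering, adjacent tetrahedra induce opposite orientations on their common face. So the sum $z_K$ of one tetrahedron in each orbit is a fundamental cycle. Every bounded alternating $\Gamma$-invariant cocycle $\Omega$ on quadruples of cusps satisfies
\begin{equation}\label{E:Gromov}
v_3\,\Omega(z_K)\le\|\Omega\|_\infty\,\Vol(M\sm K).
\end{equation}
Indeed, map the universal cover of the exterior of $K$ equivariantly to the set of cusps, each boundary component going to its own cusp. Then $\Omega$ pulls back to a bounded relative singular cocycle, and the relative simplicial volume is $\Vol(M\sm K)/v_3$ by the theorem of Gromov and Thurston~\cite[Chapter~6]{Thurston}.

\subsection{Charts and boxes}

Since $h>0$, the pressure of $F$ exceeds its integral against every invariant probability. After averaging $F$ along the flow and subtracting a constant, we may therefore assume that its pressure is~$0$ and that $\psi=-F$ is positive. This changes the law of $K_T$ by a bounded factor only, and gives $h=\int\psi\,d\mu$.

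We use the product structure of $\mu$ \cite{Haydn}, \cite[Section~3]{Climenhaga}. The strong unstable and strong stable leaves carry non-atomic measures $m^u$ and $m^s$ of full support, for which $\Phi^t$ has Jacobians $\exp(\pm\int_0^t\psi\circ\Phi^u\,du)$. Holonomies between nearby leaves have Jacobians uniformly close to~$1$. Near every point, the density of $\mu$ with respect to $m^u\otimes m^s\otimes dt$ is uniformly close to~$1$.

For $\xi\in\wt M$, the measures $\sqrt T\,m^u$ and $\sqrt T\,m^s$ on the leaves of $\xi$ define coordinates on $\Orb$ near the orbit of~$\xi$. We call this the \emph{chart} at~$\xi$. Taken positively oriented, it is defined up to a half-turn, and we always average over the two choices. We put
\[
m=T\psi\,\mu ,\qquad\text{so that}\qquad m(M)=hT,
\]
and lift $m$ to~$\wt M$. This is where the entropy enters.

Fix integers $k\ge2$ and $D\ge100$. The \emph{box} $B=B(\xi)$ of size~$k$ is the centred square of area~$k$ in the chart at~$\xi$. Its \emph{enlargement} $B^+$ is the centred square whose side is $2D^2+1$ times longer. We measure sets of boxes with~$m$.

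Given $\zeta\in\Orb$, the points $\xi$ with $\zeta\in B^+(\xi)$ fill a thin tube around the orbit~$\zeta$. Integrating $\psi$ along this orbit assigns a \emph{date} $t$ to each of them.

\begin{lemma}\label{L:Charts}
The following hold as $T\to\infty$, uniformly in $\zeta$ and in the dates.
\begin{itemize}
\item[($i$)] In the tube, $m=(1+o(1))\,dx\,dy\,dt$, where $x,y$ are the coordinates of $\xi$ in the chart at the point of $\zeta$ of date~$t$.
\item[($ii$)] On the overlap of two enlarged boxes of dates $t$ and $t'$, the change of charts multiplies horizontal lengths by $(1+o(1))e^{t'-t}$ and vertical lengths by $(1+o(1))e^{t-t'}$.
\item[($iii$)] Let $J$ be a horizontal segment through $\zeta$ contained in an enlarged box of date~$t_0$. The boxes of the tube with date at most $t_0$, and with a vertical side on a leaf meeting~$J$, have total measure $O_D(k)$.
\end{itemize}
\end{lemma}

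\begin{proof}
Enlarged boxes have diameter $o(1)$ in~$M$, which gives $(i)$. For $(ii)$, an unstable arc that is short at the later date shrinks exponentially in the past, so the integral of the H\"older function $\psi$ between the two dates varies by $o(1)$ along it. Stable arcs are symmetric. In $(iii)$, on each strong unstable arc of the tube, the relevant points $\xi$ lie in two translates, with respect to~$m^u$, of the holonomy image of~$J$. So their measure is $O_D(ke^{t-t_0})$ per unit of date.
\end{proof}

Thus later boxes are narrower and taller. By $(i)$ and $(ii)$, the boxes that contain a given rectangle of area $\alpha\in[1/a,a]$ have measure
\begin{equation}\label{E:klogk}
\int(\sqrt k\,e^{-t}-\sqrt\alpha)_+(\sqrt k\,e^{t}-\sqrt\alpha)_+\,dt+o(1)=k\log k+O_a(k).
\end{equation}

\subsection{Local statistics of a long orbit}

Take $K=K_T$. Let $P_\xi$ be the set $P$ read in the chart at~$\xi$, and let $N_a(\xi)$ be its number of points in the centred square of area~$a$. Let $\Pi$ be the Poisson process of intensity~$1$ in the plane. The next lemma is a version of the Poisson law for visits to small sets~\cite{Pitskel, Hirata}.

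\begin{lemma}\label{L:Poisson}
$(i)$ For $1\le a\le(\log T)^3$ and $r\ge1$, we have $\mathbb E\,N_a(\xi)^r\le C_ra^r$ and $\mathbb P(N_a(\xi)=0)\le Ce^{-a/C}$.

$(ii)$ Let $f$ be a function of the configuration in a fixed square, continuous at almost every value of~$\Pi$, and bounded by a polynomial in the number of points. Then $\frac1{hT}\int_Mf(P_\xi)\,dm$ tends to $\mathbb Ef(\Pi)$ in probability.
\end{lemma}

\begin{proof}
Code the flow as a suspension over a mixing subshift of finite type, so that $\mu$ comes from a Gibbs measure~$\nu$ \cite{BR, Bowen}. For admissible words we have $\nu[uw]\asymp\nu[u]\nu[w]$. For some $\theta<1$ we have $\nu[w]=O(\theta^{|w|})$, and events separated by $g$ letters are independent up to a factor $1+O(\theta^g)$.

With finitely many exceptions, periodic orbits are primitive cyclic words~$w$, and their weights are comparable to $\nu[w]$. Every word can be closed up with boundedly many letters. So for $L$ large, the words with period in $[T-L,T]$ have total measure bounded below; the imprimitive ones contribute exponentially little. Moreover a sequence begins with boundedly many such words. Hence, if we write $K_T$ from a uniformly chosen letter and extend it $\nu$-randomly, we get a sequence whose law is at most~$C\nu$.

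Let $n$ be $T$ divided by the mean of the roof function. The word of $K_T$ has length comparable to~$n$, and equivalent to $n$ in probability. A cylinder of area $a$ in a chart has measure $(1+o(1))a/n$ and is given by a word of length $O(\log T)$. Its points of $P$ are the occurrences of this word in~$K_T$. A given occurrence straddles the starting letter with probability $O(\log T/T)$. Upper bounds and convergence in probability survive a bounded change of density. We may therefore count occurrences in a $\nu$-random sequence.

Consider boundedly many words of measure comparable to $a/T$, placed at distinct starting positions. Split them into clusters wherever two consecutive starting positions differ by more than $(\log T)^2$. The clusters are independent up to a factor $1+o(1)$. In a cluster, a word that starts $g$ letters before the next one costs a factor $O(\theta^g+a/T)$, because of its first $g$ letters. The sum of these factors over $g_0\le g\le(\log T)^2$ is $O(\theta^{g_0})+o(1)$.

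A square of area $a$ is covered by boundedly many cylinders of comparable area, and contains one. Taking $g_0=1$ gives the moment bound in~$(i)$. By the second moment, a block of $T/a$ letters contains a given such word with probability bounded below. Using every other block and mixing gives the rest of~$(i)$.

For $(ii)$, draw $\xi$ and $\xi'$ independently, and fix finitely many disjoint rectangles in each chart. Up to arbitrarily small errors in area, they are unions of boundedly many disjoint cylinders of measure comparable to~$1/T$. Fix~$g_0$. For all pairs $(\xi,\xi')$ outside a set of arbitrarily small probability, no two occurrences of these words can start within $g_0$ letters of each other. Indeed, for two words from the same chart, this would put $\xi$ or $\xi'$ close to a periodic orbit of bounded period. For words from different charts, the itinerary of $\xi'$ would contain, within $O(\log T)$ letters of the origin, one of boundedly many words of measure $O(1/T)$ determined by~$\xi$. Letting $g_0$ grow, we find that the joint factorial moments converge to those of independent Poisson variables. So $(P_\xi,P_{\xi'})$ converges in law to two independent copies of~$\Pi$. For bounded $f$, the mean in $(ii)$ thus converges and the variance tends to~$0$. The general case follows from~$(i)$.
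\end{proof}

\begin{lemma}\label{L:Count}
For every $\eps>0$ there is $a$ such that, for $T$ large, the following hold with probability at least $1-\eps$. Theorem~\ref{T:AG} applies to~$K_T$, the triangulation has at most $(2+\eps)hT$ tetrahedra, and at most $\eps T$ of them come from rectangles with area outside $[1/a,a]$.
\end{lemma}

\begin{proof}
A rectangle of large area $\alpha\le(\log T)^2$ contains the centred square of area $\alpha/C$, and lies in that of area $C\alpha$, for a set of charts of measure at least~$1/C$. By Lemma~\ref{L:Poisson}$(i)$, with probability tending to~$1$ there is no empty rectangle of area $(\log T)^2$.

Assume this, and fix a small $\delta>0$. Given a rectangle, flow one of its corners until the horizontal side is a strong unstable arc of length~$\delta$. If the rectangle is empty, its vertical side then has length $o(1)$. So it lies in a chart and has area less than $(\log T)^2$. For a perfect-fit rectangle missing~$P$, the same argument at the corner opposite to the missing one would let the local product structure supply the missing corner. Hence Theorem~\ref{T:AG} applies.

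The number of tetrahedra with area in $[\alpha,2\alpha]$ is at most $C\int_M\mathbf 1_{N_{\alpha/C}=0}\,N_{C\alpha}^4\,dm$. By the Cauchy--Schwarz inequality, its mean is $O(T\alpha^4e^{-\alpha/C})$. This controls large areas. For small areas, apply Lemma~\ref{L:Poisson}$(ii)$ to the number of maximal rectangles of area less than $1/a$ in the unit square, whose Poisson mean tends to $0$ as $a$ grows. Finally apply it to the number of maximal rectangles in a box of size~$k$. Its Poisson mean is $2k\log k+O(k)$ by Lemma~\ref{L:Rectangles} below. Comparing with~\eqref{E:klogk} for large $k$ bounds the total number.
\end{proof}

\section{Combinatorics of the boxes}\label{S:Comb}

We first attach cocycles to a single box. We then pull them back to all cusps, and bound the measure of the boxes whose cocycle can be non-zero on a given quadruple.

\subsection{The volume of a permutation}\label{S:Perm}

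Let $Q$ be a set of $j$ points inside a rectangle~$B$, no two on a leaf. Let $\wh B$ be the universal cover of $B\sm Q$. A \emph{side} of $\wh B$ is a lift of one of the four sides of~$B$. A \emph{label} is a cusp or a boundary component of~$\wh B$.

Draw $j+1$ horizontal segments across $B$ that separate the points of $Q$ from each other and from the horizontal sides. We call them \emph{walls}. Their lifts cut $\wh B$ into \emph{rows}. A row contains either one cusp or one horizontal side. Its label is this cusp, or the boundary component containing this side. Vertical walls and \emph{columns} are defined likewise. For a vertical (resp.\ horizontal) side~$s$, let $S(s)$ be the set of labels of the rows (resp.\ columns) that meet~$s$. It consists of $j$ cusps and of the boundary component containing~$s$.

Let $\rho(Q)$ be the number of maximal rectangles of the set~$Q$, and let $z_Q$ be the sum of the corresponding tetrahedra, with one lift for each.

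\begin{definition}
A \emph{$Q$-cocycle} is an alternating $\pi_1(B\sm Q)$-invariant cocycle $\omega$ on quadruples of labels, with $|\omega|\le1$, that vanishes on $S(s)^4$ for every side~$s$. Let $c(Q)$ be the maximum of $\omega(z_Q)$ over all $Q$-cocycles. It depends only on the permutation that compares the horizontal and vertical orders on~$Q$. Let $c_j$ be its mean over the permutations of $j$ elements. We set
\[
v=v_3\,\limsup_{j\to\infty}\frac{c_j}{j\log j}.
\]
\end{definition}

Clearly $0\le c(Q)\le\rho(Q)$. So the next lemma, which is classical (compare~\cite{NLH}), gives $v\le2v_3$.

\begin{lemma}\label{L:Rectangles}
For a uniform permutation, the mean of $\rho(Q)$ is $2j\log j+O(j)$. The point with a given horizontal or vertical rank is a vertex of $O(\log j)$ maximal rectangles on average.
\end{lemma}

\begin{proof}
Call \emph{edge} a pair of opposite corners of an empty rectangle, both in~$Q$. Two points whose ranks in one direction differ by $d$ form an edge with probability $2/(d+1)$. So on average there are $2j\log j+O(j)$ edges, and $O(\log j)$ at a given rank. A maximal rectangle is determined by its (bottom, top) edge, and also by its (left, right) edge. Conversely, extending the rectangle of an edge horizontally gives a maximal rectangle, unless a side of $B$ is reached. This happens for at most $2j$ edges per side, since the endpoint farther from that side determines the other one up to two choices.
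\end{proof}

\begin{lemma}\label{L:Hull}
Realize $G=\pi_1(B\sm Q)$ as a discrete group of orientation-preserving isometries of~$\Hy^3$, and map the cusps equivariantly to $\partial\Hy^3$. Let $\deg_Q$ be the sum of the signed indicator functions of the straight tetrahedra given by all lifts of the maximal rectangles of~$Q$. Then
\[
\Vol\big(\{\deg_Q\ne0\}/G\big)\le v_3\,\big(c(Q)+8j\big).
\]
\end{lemma}

\begin{proof}
Extend the map equivariantly to the boundary components, using a fixed point of their cyclic stabilizer. Let $Z$ be the union of the convex hulls of the sets~$S(s)$. There are four orbits of them, and each hull is a union of at most $2j$ ideal tetrahedra. So $Z/G$ has volume at most $8jv_3$. Let $u$ be $0$ on $Z$ and the sign of $\deg_Q$ elsewhere. Integrating $u/v_3$ over oriented ideal tetrahedra defines a $Q$-cocycle~$\omega$, and $v_3\,\omega(z_Q)$ is the integral of the integer $|\deg_Q|$ over $(\Hy^3\sm Z)/G$.
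\end{proof}

\subsection{Projection to a box}

We return to $P\subset\Orb$. A \emph{line} is a lift to $Y$ of a leaf that misses~$P$. It cuts $Y$, and the set of cusps, into two \emph{half-planes}. We neglect the null set of boxes for which a leaf used below meets~$P$.

A \emph{lifted box} $\wt B$ is a point $\xi\in\wt M$ together with a component of the preimage of $B(\xi)\sm P$ in~$Y$. Lifted boxes are measured by $m$ times the counting measure. For a side $s$ of~$\wt B$, let $\ell(s)$ be the line containing it, and $H(s)$ the open half-plane bounded by $\ell(s)$ away from~$\wt B$.

\begin{lemma}\label{L:Planes}
\begin{itemize}
\item[($i$)] The sets $H(s)$ cover $Y\sm\wt B$, and two of them meet only if the sides share a corner. A line that misses $\wt B$ lies in one of them.
\item[($ii$)] A lift of a rectangle that misses $\wt B$ lies in some $H(s)$. Two disjoint lifted boxes have respective sides $s,s'$ with $H(s)\cup H(s')=Y$. The intersection of two lifted boxes is connected.
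\item[($iii$)] Two horizontal lines that cross two vertical lines cut out an empty rectangle.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ The lines $\ell(s)$ are locally finite, cross only at corners of~$\wt B$, and $\ell(s)\sm s$ lies in the two adjacent half-planes. So the union of $\wt B$ and the $H(s)$ is open and closed. A vertical line missing $\wt B$ either meets the half-plane of a vertical side, and then lies in it, or is covered by the disjoint half-planes of the horizontal sides. Horizontal lines are symmetric.

$(ii)$ Suppose that a lift $\wt R$ meets $H(s)$ and lies in no half-plane of~$\wt B$. Then it meets $\ell(s)$. If it misses~$s$, it meets an adjacent $H(s')$, hence also $\ell(s')$, and so contains the corner $\ell(s)\cap\ell(s')$. This proves the first claim. For the second, apply $(i)$ to the line $\ell(s)$ and the other box. The third follows from van Kampen's theorem: two rectangles meet in a rectangle, and the corresponding free factors of the fundamental group of their punctured union meet in the free factor of the intersection.

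$(iii)$ The boundary of the rectangle lifts to a closed curve, so it surrounds no puncture.
\end{proof}

Every cusp $a$ has a \emph{gate} on~$\wt B$. A cusp of $\wt B$ is its own gate. If $a\in H(s)$ with $s$ vertical, the gate is the point of $s$ such that $a$ is above the lines crossing $s$ below it, and below the lines crossing $s$ above it. The definition for horizontal $s$ is symmetric. If $a$ lies in two half-planes, both definitions give their common corner, and we call $a$ \emph{cornered}.

Cut $B$ into $Dk$ equal horizontal \emph{bands}. A band is \emph{screened} if its prolongation across $B^+$ contains a point of $P$ to the left of $B$ and another to the right. Do the same vertically. The box is \emph{good} if the eight bands next to each side are screened and contain no point of~$P$. A point of $P$ in a good box is \emph{admissible} if, in both directions, the bands at distance at most $7$ from its own are screened and contain no other point of~$P$.

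Let $Q$ be a non-empty set of admissible points. Draw a horizontal wall uniformly at random in the fourth band above each point of~$Q$, and in the fourth band below the lowest one. Draw vertical walls likewise. In each direction we then have:
\begin{itemize}
\item[$(\ast)$] Walls and points of $Q$ lie in screened bands. They are separated from each other, and from the parallel sides of~$B$, by at least three whole screened bands.
\end{itemize}
Filling the punctures outside $Q$ gives a map $\wt B\to\wh B$, through which we read rows, columns and the sets~$S(s)$.

\begin{definition}
The \emph{projection} $p(a)$ of a cusp $a$ is the label of the column of its gate if the gate is on a horizontal side, and the label of its row otherwise.

The cusp $a$ is \emph{parallel} to a vertical side $s$ if $a\in H(s)$, or if it is separated from $s$ by a vertical line that crosses some horizontal line through $s$ beyond the far end of~$B^+$. The definition for horizontal sides is symmetric.
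\end{definition}

The projection of a cornered cusp is a boundary component.

\begin{lemma}\label{L:Parallel}
If $a$ is parallel to $s$, then $p(a)\in S(s)$, and $a\in H(s')$ for a side $s'$ with the same direction as~$s$.
\end{lemma}

\begin{proof}
Assume that $s$ is vertical and $a\notin H(s)$. Let $\lambda$ and $\ell$ be the horizontal and vertical lines of the definition. The line $\lambda$ leaves $\wt B$ through a side $s'$, and $a\in H(s')$. The lines crossing $s'$ between $\lambda$ and the gate separate $a$ from~$\lambda$, so they cross~$\ell$. By Lemma~\ref{L:Planes}$(iii)$, there is no whole screened band between $\lambda$ and the gate. By $(\ast)$, either no wall separates them, or one wall does and no point of $Q$ lies between it and~$\lambda$. In both cases the row of the gate meets~$s$.
\end{proof}

\subsection{The boxes that see a simplex}

Let $\sigma$ be any quadruple of cusps, which we call its \emph{vertices}. We say that $\sigma$ is \emph{essential} for $\wt B$, $Q$ and the walls if its vertices have distinct projections and are not all parallel to one side. Otherwise every $Q$-cocycle vanishes on $p(\sigma)$. We put
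\[
w(\sigma)=\int_{\text{good lifted boxes}}\max_Q\ \mathbb P(\sigma\text{ is essential}),
\]
where the probability refers to the walls.

\begin{proposition}\label{P:Key}
For $T$ large in terms of $k$ and~$D$, every orbit $K$ and every $\sigma$ satisfy
\[
w(\sigma)\le k\log k+O_D(k).
\]
\end{proposition}

By~\eqref{E:klogk}, the main term is the one expected for a single small tetrahedron. Call $\wt B$ \emph{central} if no $H(s)$ contains two vertices of~$\sigma$. The proposition is the sum of the next two lemmas.

\begin{lemma}\label{L:NonCentral}
The non-central boxes contribute $O_D(k)$ to $w(\sigma)$.
\end{lemma}

\begin{proof}
\emph{Step 1. If $\sigma$ is essential for a non-central box, there are a side $s$ and vertices $a,b,d$ such that $a,b\in H(s)$, the vertex $d$ is not parallel to~$s$, and no $H(s')$ contains $d$ together with $a$ or~$b$.}

Take $H(s)$ containing at least two vertices. At most one of them is cornered, since the projections are distinct. If two are not cornered, we take them, together with any $d$ not parallel to~$s$. Otherwise $H(s)$ contains exactly a vertex $a$, which also lies in some $H(s')$, and a non-cornered vertex~$b$. We are done unless all vertices not parallel to $s$ lie in $H(s')$. In that case $H(s')$ contains a second vertex, and we repeat the argument with~$s'$. If it fails again, the fourth vertex lies outside $H(s)\cup H(s')$ and is parallel to both $s$ and~$s'$. By Lemma~\ref{L:Parallel} it is cornered and projects to the boundary component in $S(s)$, which is $p(a)$. This is a contradiction.

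We now fix $a,b,d$ and, by symmetry, take $s$ vertical. Let $\mathcal F$ be the family of good lifted boxes as in Step~1 for which $a$ and $b$ have distinct gates.

\smallskip
\emph{Step 2. The enlargements have a common point.}

The vertical lines that separate $\{a,b\}$ from $d$ are linearly ordered, from $\{a,b\}$ towards~$d$. They include the lines $\ell(s)$ of~$\mathcal F$. For such a line~$\ell$, let $\Lambda(\ell)$ be the set of horizontal lines that cross $\ell$ and separate $a$ from~$b$. Such a horizontal line crosses all earlier vertical lines too, so $\Lambda(\ell)$ decreases with~$\ell$. By monotone convergence we may assume that $\mathcal F$ has a first line and a last line~$\ell_*$.

The lines of $\Lambda(\ell_*)$ cross $\ell_*$ in an interval. Let $\zeta$ be the point of its closure where they switch from having $d$ above to having $d$ below; it is an endpoint if there is no switch. Consider a box of $\mathcal F$, with side~$s$. Suppose that a line of $\Lambda(\ell_*)$ crosses $\ell(s)$ above~$s$, and let $s'$ be the side at the top of~$s$. Then $\ell(s')$ lies between two lines separating $a$ from~$b$. So exactly one of $a,b$ is in $H(s')$, and $d$ is below $\ell(s')$. As $\ell_*$ separates $d$ from the other one, it is not contained in $H(s')$. Hence $\ell(s')\in\Lambda(\ell_*)$. The same holds at the bottom of~$s$.

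Therefore $\zeta$ is a finite limit of points $\lambda\cap\ell_*$, where $\lambda\in\Lambda(\ell_*)$ meets~$s$. Since $d$ is not parallel to~$s$, these points project into~$B^+$. So does~$\zeta$, and we now regard it as a point of~$\Orb$.

The lines of $\mathcal F$ cross a common horizontal line, so they project to distinct leaves. Hence a box has at most two lifts in~$\mathcal F$, and $\mathcal F$ has measure $O_D(k)$ per unit of date.

\smallskip
\emph{Step 3. Summation over the dates.}

Let $I\subset s$ be the segment between the gates of $a$ and~$b$. If $p(a)\ne p(b)$, a wall meets~$I$. Then either $I$ contains a whole screened band, or $I$ is interior to $s$ and no longer than two bands. We call the box \emph{thick} or \emph{thin} accordingly.

For a thick box, every earlier line crosses all horizontal lines through~$I$. By Lemma~\ref{L:Planes}$(iii)$ and screening, its leaf meets~$B^+$. So the horizontal segment $J$ from $\zeta$ to the leaf of the first line of $\mathcal F$ lies in the enlargement of every thick box. By Lemma~\ref{L:Charts}$(iii)$, thick boxes have measure $O_D(k)$.

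Among thin boxes, we may again assume that one has the first line. Let $t_1$ be its date, and let $J$ now join $\zeta$ to the leaf of this line. Thin boxes of date at most $t_1$ have measure $O_D(k)$, by Lemma~\ref{L:Charts}$(iii)$. For a thin box, the lines through $I$ make up all of $\Lambda(\ell(s))$, and these sets decrease. So at date $t>t_1$, the segment $I$ has length $O(e^{t_1-t})$ bands, and meets a wall with probability $O(e^{t_1-t})$. Integrating over $t$ gives $O_D(k)$.
\end{proof}

\begin{lemma}\label{L:Central}
The central boxes contribute at most $k\log k+O_D(k)$ to $w(\sigma)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:Planes}$(ii)$, two central lifted boxes meet, since otherwise two half-planes would contain all four vertices. So a box has at most one central lift, and all these boxes contain a common point $\zeta\in\Orb$. Their measure is at most $(1+o(1))k$ per unit of date.

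Let $\wt B_0$ be a central box of date $t_0$ for which $\sigma$ is essential, for some choice of $Q$ and walls. Let $\wt B$ be a central box of date $t\le t_0-\log(2Dk)$. Discarding a set of measure $O_D(k)$ by Lemma~\ref{L:Charts}$(iii)$, we may assume that $B$ crosses $B_0^+$ from left to right. We claim that $\sigma$ is essential for $\wt B$ with probability $O_D(ke^{t-t_0})$. These boxes then contribute $O_D(k)$, while those of date between $t_0-\log(2Dk)$ and $t_0$ contribute at most $k\log k+O_D(k)$. The lemma follows by letting $t_0$ tend to its supremum.

The box $B$ meets at most two horizontal bands of~$B_0$. Extend their union upwards and downwards until it includes one more screened band, or reaches a side. This gives a strip $U$ with at most four screened bands. Let $\wt U$ be its lift in $\wt B_0$ that meets~$\wt B$.

At most two vertices have their gate on $\wt B_0$ in~$\wt U$. Indeed, if $U$ touches no horizontal side, then by $(\ast)$ it contains at most one wall or point of~$Q$, so $\wt U$ meets at most two rows. If $U$ touches a horizontal side, it contains no wall and no puncture. Then $\wt U$ lies in one row and contains one horizontal side, beyond which there is at most one vertex, by centrality.

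Let $a$ be a vertex whose gate on $\wt B_0$ is outside~$\wt U$. It is separated from $\wt U$ by a line $\lambda$ along a horizontal edge of~$\wt U$. This line misses~$\wt B$, so $\lambda$ and $a$ lie in $H(s)$ for some side $s$ of~$\wt B$. The line $\ell(s)$ meets the connected set~$\wt U$. Hence $s$ is horizontal, $s$ meets~$\wt U$, and a screened band of $B_0$ lies between the leaves of $s$ and~$\lambda$.

Suppose that the gate of $a$ on $s$ is outside the width of~$B_0^+$. Then a vertical line $\ell$ through~$s$, outside this width, separates $a$ from~$\wt B_0$. The closed half-plane beyond $\lambda$ contains $a$ and meets~$\wt B_0$, so $\ell$ crosses~$\lambda$. Also $\ell$ lies in $H(s_0)$ for a vertical side $s_0$ of~$\wt B_0$. So both $\ell$ and $\ell(s_0)$ cross both $\ell(s)$ and~$\lambda$. By Lemma~\ref{L:Planes}$(iii)$, this contradicts screening.

Thus two vertices have their gates on horizontal sides of~$\wt B$, within the vertical strip of $B$ cut out by~$B_0^+$. These gates lie in the same lift of the strip, because $\wt B\cap\wt B_0$ is connected. Their projections are therefore equal, unless a vertical wall of $B$ falls in the strip. The strip is $O_D(ke^{t-t_0})$ bands wide, which proves the claim.
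\end{proof}

\section{The asymptotic volume}\label{S:Volume}

We now prove the upper bound, the lower bound, and the positivity of~$v$, in this order.

\subsection{Proof of the main result}

Write $X=M\sm K_T$. We work on the event of Lemma~\ref{L:Count}, and $T$ always tends to infinity after all other parameters are fixed.

\begin{proposition}\label{P:Upper}
For every $\eps>0$, we have $\Vol(X)\le(vh+\eps)T$ with probability tending to~$1$.
\end{proposition}

\begin{proof}
Identify the cusps with the parabolic points in $\partial\Hy^3$, and straighten the tetrahedra. Since $z_K$ is a fundamental cycle, almost every $y\in\Hy^3$ lies in finitely many of them, and their signs add up to~$\pm1$. Take $a$ from Lemma~\ref{L:Count} and $N=\lceil1/\eps\rceil$. Discard the points that lie in more than $N$ tetrahedra, or in one whose rectangle has area outside $[1/a,a]$. They have volume $O(\eps T)$ in~$X$.

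Put $\delta=\eps/N$ and $r=N^3$. For sizes $k_1<\dots<k_r$, let $\mathcal B_i(\tau)$ be the set of lifted boxes of size $k_i$ that contain the lifted rectangle of the tetrahedron~$\tau$. By~\eqref{E:klogk}, we can choose the sizes large and far apart so that the following holds. For areas in $[1/a,a]$, the set $\mathcal B_i(\tau)$ has measure between $(1-\delta)k_i\log k_i$ and $(1+\delta)k_i\log k_i$. The same is true of the set of lifted boxes of size $k_i$ containing a given one of smaller size.

Fix a remaining point~$y$. For each pair $\tau,\tau'$ of tetrahedra containing~$y$, exclude the first index $i$ for which $\mathcal B_i(\tau)$ meets $\mathcal B_i(\tau')$. At most $N^2$ indices are excluded. For any other index, two of these sets are either disjoint or share a measure at least $(1-\delta)k_i\log k_i$. So meeting is an equivalence relation among them. In some class, the signs have a non-zero sum. For every lifted box in the intersection of the sets of this class, the function of Lemma~\ref{L:Hull}, for $Q=P\cap B$, is non-zero at~$y$. This intersection has measure at least $(1-3\eps)k_i\log k_i$.

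We integrate over $y$ modulo~$\Gamma$, exchange the integrals, and apply Lemma~\ref{L:Hull}. This gives
\[
\Vol(X)\le O(\eps T)+\frac1r\sum_{i=1}^r\frac{v_3}{k_i\log k_i}\int_M\big(c(P\cap B_i)+8\,|P\cap B_i|\big)\,dm,
\]
where $B_i$ is the box of size~$k_i$. Poisson points in a square define a uniform permutation. By Lemma~\ref{L:Poisson} and the definition of~$v$, the right-hand side is at most $vhT+O(\eps T)$ when $k_1$ is large. As $\eps$ is arbitrary, this concludes.
\end{proof}

For lower bounds we use the following construction. Suppose that a rule, depending only on the configuration in~$B^+$, retains some good boxes and picks in each a possibly random set $Q$ of admissible points. For each permutation, fix a $Q$-cocycle $\omega_Q$ with $\omega_Q(z_Q)=c(Q)$. Define
\[
\Omega(\sigma)=\int_{\text{retained lifted boxes}}\mathbb E\ \omega_Q\big(p(\sigma)\big),
\]
the expectation being over $Q$ and the walls. By Proposition~\ref{P:Key} the integral converges absolutely. So $\Omega$ is an alternating $\Gamma$-invariant cocycle, and~\eqref{E:Gromov} gives
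\begin{equation}\label{E:Lower}
\Vol(X)\ge\frac{v_3\,\Omega(z_K)}{k\log k+O_D(k)},\qquad
\Omega(z_K)=\int_M\mathbf 1_{\text{retained}}\ \mathbb E\sum_\tau\omega_Q\big(p(\tau)\big)\,dm .
\end{equation}
Here one lift $\wt B$ is chosen for each point of~$M$, and $\tau$ runs over all tetrahedra modulo its stabilizer $\pi_1(B\sm P)$.

\begin{proposition}\label{P:Lower}
For every $\eps>0$, we have $\Vol(X)\ge(vh-\eps)T$ with probability tending to~$1$.
\end{proposition}

\begin{proof}
Take $D$ large, put $\eta=D^{-1/2}$, take $k$ large in terms of~$D$, and put $j=\lfloor(1-2\eta)k\rfloor$. Admissibility of a point consists of a condition on its height and one on its abscissa. Retain a good box if it has between $(1-\eta)k$ and $(1+\eta)k$ points, and if each condition fails at most $\eta k/2$ times. Let $Q$ be a uniform random set of $j$ admissible points. Let $n$ be the number of maximal rectangles of $P$ in $B$ whose four vertices are in~$Q$.

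These $n$ rectangles give essential tetrahedra, which project to $n$ of the $\rho(Q)$ terms of~$z_Q$. So they contribute at least $c(Q)-\rho(Q)+n$ to the sum in~\eqref{E:Lower}. Every other essential tetrahedron contributes at least~$-1$. The integral of the expected number of essential tetrahedra is at most the sum of $w(\tau)$ over the terms $\tau$ of~$z_K$. Hence
\begin{equation}\label{E:Eval}
\Omega(z_K)\ge\int_M\mathbf 1_{\text{retained}}\ \mathbb E\big(c(Q)-\rho(Q)+2n\big)\,dm-\sum_\tau w(\tau).
\end{equation}
By Lemma~\ref{L:Count} and Proposition~\ref{P:Key}, the last sum is at most $(2+\eta)hT\,k\log k$.

By Lemma~\ref{L:Poisson}, the integral can be computed for the Poisson process. A band has area $1/D$, and each of its two prolongations has area~$D$. So a box fails to be good, and a given point fails to be admissible, with probability $O(1/D)$. Thus the box is retained with probability $1-O(\eta)$.

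Condition on the points outside~$B$, on the set of heights and on the set of abscissas in~$B$. These data determine whether $B$ is retained, and leave the permutation of $P\cap B$ uniform. Permuting heights among the points of $Q$ preserves admissibility, so the permutation of $Q$ is uniform too. Therefore $c(Q)$ has mean~$c_j$, and $\rho(Q)$ has mean at most $2k\log k+O(k)$. By Lemma~\ref{L:Rectangles}, on average $O(\eta k\log k)$ maximal rectangles of $P\cap B$ have a non-admissible vertex. Each admissible point is left out of $Q$ with probability at most~$3\eta$. So $n$ has mean at least $(2-O(\eta))k\log k$.

Now~\eqref{E:Eval} gives $\Omega(z_K)\ge hT\,(c_j-O(\eta)\,k\log k)$, with an absolute constant. Every large $j$ arises from some~$k$, so we can choose $j$ with $v_3c_j\ge(v-\eta)j\log j$. Then~\eqref{E:Lower} yields $\Vol(X)\ge(v-O(\eta))hT$.
\end{proof}

\begin{proposition}\label{P:Positive}
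The constant $v$ is positive.
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the lattice $\Z^2$ in orthonormal eigencoordinates of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $\kappa>1$ be the leading eigenvalue. This is the set $P$ for the orbit of the origin in the suspension flow. The corresponding triangulation is that of the figure-eight knot complement by two regular ideal tetrahedra. For each $i\in\Z$, there are two translation classes of maximal rectangles, with sides comparable to $\kappa^i$ and~$\kappa^{-i}$. Non-zero vectors $(x,y)$ of $\mathcal L$ satisfy $|xy|\ge1/3$.

Fix $D$ larger than the areas of these rectangles. In a square $B$ of area~$k$, all bands are then screened. Two lattice points of $B$ are more than eight bands apart, since $8/D<1/3$. The outer bands have total area at most $32/D<1$. So for some generic translate of~$\mathcal L$, the square is good and all points of $Q=\mathcal L\cap B$ are admissible. We have $\rho(Q)\ge k\log k/C$. The regular tetrahedra have disjoint interiors, so Lemma~\ref{L:Hull} gives
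\[
c(Q)\ge\rho(Q)-8|Q|\ge k\log k/C-O(k).
\]

Now take any $\Phi$ and~$F$. Retain the boxes whose configuration in $B^+$ is a small perturbation of the one above, with the same orders and bands, and take $Q=P\cap B$. This event has positive Poisson probability. Consider a tetrahedron $\tau$ whose lifted rectangle $\wt R$ is not contained in~$\wt B$, and suppose $\omega_Q(p(\tau))\ne0$. By Lemma~\ref{L:Planes}$(ii)$, $\wt R$ meets~$\wt B$. So $R$ determines $\tau$ modulo $\pi_1(B\sm P)$, and the gates of the vertices lie in the closure of $\wt R\cap\wt B$.

If $R\cap B$ lay within two consecutive bands, then by $(\ast)$ the projections would take at most two values, or lie in one set~$S(s)$. So $R$ spans a whole band in each direction, and by screening $R\subset B^+$. It therefore corresponds to a maximal rectangle of $\mathcal L$ that meets $\partial B$ and has $\kappa^{|i|}=O_D(\sqrt k)$. There are $O_D(\sqrt k\,\kappa^{|i|})$ of those for each~$i$, hence $O_D(k)$ in all.

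The sum in~\eqref{E:Lower} is thus at least $c(Q)-O_D(k)$, which is positive for a fixed large~$k$. By Lemma~\ref{L:Poisson}, $\Vol(X)/T$ is bounded away from~$0$ with probability tending to~$1$. Proposition~\ref{P:Upper} then forces $v>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Hyperbolicity follows from Lemma~\ref{L:Count}, and convergence from Propositions~\ref{P:Upper} and~\ref{P:Lower}. The constant $v$ was defined in Section~\ref{S:Perm} without reference to the flow. It lies in $(0,2v_3]$ by Proposition~\ref{P:Positive} and Lemma~\ref{L:Rectangles}.
\end{proof}

\begin{corollary}\label{C:Geodesics}
Let $\Sigma$ be a closed orientable hyperbolic surface or $2$-orbifold, and let $\eps>0$. Among the primitive closed geodesics $\gamma$ of length at most~$T$, the proportion of those whose lift $\vec\gamma$ to the unit tangent bundle satisfies
\[
\left|\frac{\Vol(T^1\Sigma\sm\vec\gamma)}{\mathrm{length}(\gamma)}-v\right|<\eps
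\]
tends to~$1$. In particular, the limit does not depend on~$\Sigma$.
\end{corollary}

\begin{proof}
The geodesic flow has topological entropy~$1$. Apply Theorem~\ref{Main} with $F=0$ to the successive intervals of length~$L$.
\end{proof}

\begin{corollary}\label{C:Helicity}
There are infinitely many ergodic volume-preserving flows on rational homology spheres of total volume~$1$ that have the same helicity and pairwise distinct asymptotic hyperbolic volumes.
\end{corollary}

\begin{proof}
Let $\Sigma$ be a hyperbolic sphere with three cone points. Then $T^1\Sigma$ is a rational homology sphere, and the normalized Liouville volume is the measure of maximal entropy of the geodesic flow. Let $\alpha$ be the contact form, and $V=\int\alpha\wedge d\alpha=4\pi^2|\chi(\Sigma)|$. The helicity for the normalized volume is $\int\alpha\wedge d\alpha/V^2=1/V$. After multiplying the vector field by $\sqrt V$, the helicity is~$1$ and the limit in Theorem~\ref{Main} is $v\sqrt V$. The number $V$ takes infinitely many values.
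\end{proof}

\subsection{Further questions}\label{S:Questions}

Our definition of $v$ gives no formula for it, and the lower bound in Proposition~\ref{P:Positive} is very poor. The ratio $v/2$ plays the role of the mean volume of a tetrahedron.

\begin{question}
What is the value of~$v$?
\end{question}

The local statistics of Lemma~\ref{L:Poisson} come from symbolic dynamics alone. By contrast, Proposition~\ref{P:Key} uses that a stable and an unstable leaf meet at most once. We have no substitute for this fact for a general template, or for a non-uniformly hyperbolic flow.

\begin{question}
Is the volume of a typical Lorenz knot coded by a word of length $n$ asymptotic to $v\,n\log2$?
\end{question}

\begin{question}
Let $\Phi$ be a smooth ergodic volume-preserving flow on the $3$-sphere, with entropy~$h$. Close a typical arc of orbit of duration $T$ by a geodesic segment. Is the simplicial volume of the resulting knot complement equal to $vhT/v_3+o(T)$?
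\end{question}

\begin{thebibliography}{99}

\bibitem{AgolHaken} I. Agol, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, arXiv:math/9906182.
\bibitem{Arnold} V. I. Arnold, \emph{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. 5 (1986).
\bibitem{Baader} S. Baader, \emph{Asymptotic link invariants for ergodic vector fields}, arXiv:0803.0898.
\bibitem{BM} S. Baader, J. March\'e, \emph{Asymptotic Vassiliev invariants for vector fields}, arXiv:0810.3870.
\bibitem{Barbot} T. Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem{Behrstock} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).
\bibitem{BPS} M. Bergeron, T. Pinsky, L. Silberman, \emph{An upper bound for the volumes of complements of periodic geodesics}, arXiv:1412.2446.
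\bibitem{Bowen} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem{BR} R. Bowen, D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem{Climenhaga} V. Climenhaga, \emph{SRB and equilibrium measures via dimension theory}, arXiv:2009.09260.
\bibitem{CKMV} T. Cremaschi, Y. Krifka, D. Mart\'inez-Granado, F. Vargas Pallete, \emph{Volume bound for the canonical lift complement of a random geodesic}, arXiv:2108.08419.
\bibitem{Dehornoy} P. Dehornoy, \emph{On the zeroes of the Alexander polynomial of a Lorenz knot}, arXiv:1110.4178.
\bibitem{DRtrunk} P. Dehornoy, A. Rechtman, \emph{The trunkenness of a volume-preserving vector field}, Nonlinearity 30 (2017).
\bibitem{DR} P. Dehornoy, A. Rechtman, \emph{Vector fields and genus in dimension 3}, arXiv:1910.03450.
\bibitem{Fenley} S. Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. 139 (1994).
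\bibitem{FPS} S. Fenley, T. Pinsky, M. Shannon, \emph{Hyperbolicity of complements of orbits in Anosov flows}, arXiv:2607.28139.
\bibitem{FH} M. Freedman, Z.-X. He, \emph{Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. 134 (1991).
\bibitem{GG} J.-M. Gambaudo, \'E. Ghys, \emph{Signature asymptotique d'un champ de vecteurs en dimension 3}, Duke Math. J. 106 (2001).
\bibitem{Haydn} N. Haydn, \emph{Canonical product structure of equilibrium states}, Random Comput. Dynam. 2 (1994).
\bibitem{Hirata} M. Hirata, \emph{Poisson law for Axiom A diffeomorphisms}, Ergodic Theory Dynam. Systems 13 (1993).
\bibitem{HRST} C. Hodgson, J. H. Rubinstein, H. Segerman, S. Tillmann, \emph{Veering triangulations admit strict angle structures}, Geom. Topol. 15 (2011).
\bibitem{LMT} M. Landry, Y. Minsky, S. Taylor, \emph{Flows, growth rates, and the veering polynomial}, arXiv:2107.04066.
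\bibitem{MM} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).
\bibitem{NLH} A. Naamad, D. T. Lee, W.-L. Hsu, \emph{On the maximum empty rectangle problem}, Discrete Appl. Math. 8 (1984).
\bibitem{Pitskel} B. Pitskel, \emph{Poisson limit law for Markov chains}, Ergodic Theory Dynam. Systems 11 (1991).
\bibitem{RM} J. A. Rodr\'iguez Migueles, \emph{A lower bound for the volumes of complements of periodic geodesics}, arXiv:1711.10757.
\bibitem{Thurston} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.
\bibitem{Tsang} C. C. Tsang, \emph{Constructing Birkhoff sections for pseudo-Anosov flows with controlled complexity}, arXiv:2206.09586.

\end{thebibliography}

\end{document}
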